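\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathfrak e}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}
\title{Asymptotic stability of solitary waves of the cold ion Euler--Poisson system on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
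\maketitle

\begin{abstract}
We prove that the pressureless Euler--Poisson system with Boltzmann electrons has a unique global entropy solution for every datum of finite energy. Its small solitary waves, and all the spectrally stable ones, are orbitally and asymptotically stable in the energy space. Nothing is assumed for $t>0$, and the solution may contain delta shocks and vacuum. For the Vlasov--Poisson system the same proof shows that such a wave can be destroyed only by fast ions passing near it.
\end{abstract}

\section{Introduction}

We study the Euler--Poisson system for cold ions,
\begin{equation}\label{EP}
\left\{\begin{aligned}
&\partial_t\rho+\partial_x(\rho u)=0,\\
&\partial_t(\rho u)+\partial_x(\rho u^2)=-\rho\,\partial_x\phi,\qquad (t,x)\in\R_+\times\R,\\
&-\partial_x^2\phi=\rho-e^\phi ,
\end{aligned}\right.
\end{equation}
with background state $(\rho,u,\phi)=(1,0,0)$. The unknowns are the ion density $\rho$, the ion velocity $u$ and the potential $\phi$, while $e^\phi$ is the electron density. This is the case $K=0$ of the model with ion pressure $K\rho$. It is the setting of Sagdeev's ion acoustic solitary waves $S_c=(\rho_c,u_c,\phi_c)$ \cite{Sag}. They exist for $1<c<c_*$, where $c_*\approx1.585$ solves $e^{c^2/2}=1+c^2$.

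Haragus and Scheel \cite{HS} proved that the small waves are spectrally stable, and found numerically that large waves become unstable. For $K>0$, linear stability of small waves is due to Bae and Kwon \cite{BK22}. Rousset and Sun \cite{RS} proved nonlinear stability under localized three dimensional perturbations, and recorded the one dimensional problem as open. The closest work is that of Bae, Cuccagna and Maeda \cite{BCM}. For $K>0$ they show that a solution which is \emph{assumed} to stay $H^1$ close to a small wave for all times converges locally to a wave. Their virial inequalities need $K>0$, and they raise the corresponding conditional question for $K=0$.

Three obstacles stand in the way of a nonlinear theory for \eqref{EP}. Smooth solutions break down and the density blows up \cite{BCK,BKK}. The Hessian of the energy--momentum functional has infinitely many directions of each sign. Finally, without pressure the energy controls $\rho-1$ only in $H^{-1}$. In this paper we prove stability with no condition on the solution for $t>0$.

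\subsection{Main result}

A \emph{state} is a Radon measure $f\ge0$ on $\R_x\times\R_v$ with $\iint v^2f<\infty$, whose density $\rho=\int f\,dv$ satisfies $\rho-1\in H^{-1}(\R)$. We put $m=\int vf\,dv$. A pair $(\rho,u)$ with $u\in L^2(\rho)$ is identified with the \emph{monokinetic} state $\rho(dx)\delta_{u(x)}(dv)$. Each state has a unique potential $\phi\in H^1$, and $\phi_x$ is bounded and locally of bounded variation (Lemma \ref{lem:poisson}). At a jump we give $\phi_x$ the mean of its one sided limits. The energy is
\[
E(f)=\frac12\iint v^2f+\mathcal W(\rho),\qquad
\mathcal W(\rho)=\int\Big(\frac{\phi_x^2}2+g(\phi)\Big)dx,\qquad g(s)=(s-1)e^s+1 .
\]
For $(\bar\rho,\bar u,\bar\phi)=S_c(\cdot-D)$ and $\psi=\phi-\bar\phi$, the relative energy is
\begin{equation}\label{rel}
\ee[f|c,D]=\frac12\int(v-\bar u)^2f\,dv+\frac{\psi_x^2}2+e^{\bar\phi}g(\psi),\qquad \cE[f|c,D]=\int_\R\ee[f|c,D].
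\end{equation}
For monokinetic states, $\cE$ is comparable to $\|u-\bar u\|_{L^2(\rho)}^2+\|\rho-\bar\rho\|_{H^{-1}}^2$ when either quantity is small.

A \emph{dissipative solution} on $[0,T)$ is a vaguely right continuous family of states such that $E(f(t))\le E(f(0))$ for all $t$, $\iint|v|^3f\in L^1_{\rm loc}(0,T)$, and in distributions
\begin{equation}\label{diss}
\begin{gathered}
\rho_t+m_x=0,\qquad m_t+\partial_x\!\int v^2f\,dv=-\rho\phi_x,\\
\partial_t\!\int\frac{v^2}2f\,dv+\partial_x\!\int\frac{v^3}2f\,dv\le-m\phi_x .
\end{gathered}
\end{equation}
The monokinetic ones are weak solutions of \eqref{EP} that satisfy the energy inequality. The relations \eqref{diss} also hold, by taking moments, for solutions of the Vlasov--Poisson system
\begin{equation}\label{VP}
f_t+vf_x-\phi_xf_v=0,\qquad-\phi_{xx}=\rho-e^\phi .
\end{equation}

To select one solution of \eqref{EP} we use the Lagrangian formulation of Brenier, Gangbo, Savar\'e and Westdickenberg \cite{BGSW}. Given a state $(\rho_0,u_0)$, let $X_0:\R\to\R$ be a nondecreasing map that pushes Lebesgue measure $d\alpha$ forward to $\rho_0$. It is unique up to a shift of the label $\alpha$. Let $\cC$ be the set of nondecreasing functions in $X_0+L^2(\R)$. For $X\in\cC$ let $M$ be the generalized inverse of $X$, so that $\rho=M_x$ is its density. Set
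\begin{equation}\label{force}
Q=M+\phi_x,\qquad F[X](\alpha)=\alpha-Q(X(\alpha)).
\end{equation}
Note that $Q_x=e^\phi$, and that $F=-\phi_x\circ X$ outside the intervals on which $X$ is constant. An \emph{entropy solution} is a locally Lipschitz curve $(X,Y)$ in $\cC\times L^2$, starting at $(X_0,u_0\circ X_0)$, such that for a.e. $t$
\begin{equation}\label{incl}
\dot Y=F[X],\qquad\langle Y-\dot X,Z-X\rangle\le0\quad\text{for all }Z\in\cC .
\end{equation}
Its state $f(t)$ is the image of $d\alpha$ under $(X,\dot X)$, where $\dot X$ is the right derivative. Classical solutions are entropy solutions, with $Y=\dot X$. For finite mass, Carrillo and Galtung \cite{CG} showed that formulations of this type agree with entropy solutions of the scalar law for $M$.

\begin{theorem}\label{thm:wp}
Every state $(\rho_0,u_0)$ has a unique entropy solution on $[0,\infty)$. It is a dissipative solution. For a.e. $t$ it is monokinetic and $\|u(t)\|_{L^\infty(\rho)}\le C(1+t^{-1})$, where $C$ depends only on the energy. The map $(X,Y)(0)\mapsto(X,Y)(t)$ is Lipschitz on bounded subsets of $\cC\times L^2$.
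\end{theorem}

Spectral stability, and the exponent $a>0$ that comes with it, are defined in Definition \ref{def:spec}. It holds for all $c_0\in(1,1+\varepsilon_0)$, for some $\varepsilon_0>0$. Our main result is the next theorem.

\begin{theorem}\label{thm:main}
Let $S_{c_0}$ be spectrally stable and let $\max(1,\|u_{c_0}\|_\infty)<\sigma_1<c_0$. There are $\delta_0,C>0$ with the following property. If $f$ is an entropy solution with
\[
\delta^2:=\cE[f(0)|c_0,0]\le\delta_0^2,
\]
then there are a Lipschitz function $(c,D)$ on $[0,\infty)$ and a number $c_+$ such that
\begin{align}
&\sup_{t\ge0}\cE[f(t)|c_0,D(t)]\le C\delta^2,\label{main1}\\
&\sup_{t\ge0}|c(t)-c_0|^2+\int_0^\infty dt\int e^{-4a|x-D(t)|}\ee[f(t)|c(t),D(t)]\le C\delta^2,\label{main2}\\
&c(t)\to c_+,\quad\frac{D(t)}t\to c_+,\quad\int_{x>\sigma_1t}\ee[f(t)|c_+,D(t)]\to0\quad\text{as }t\to\infty.\label{main3}
\end{align}
\end{theorem}

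We deduce it from a statement on all dissipative solutions, which covers \eqref{VP} as well.

\begin{theorem}\label{thm:kin}
Let $S_{c_0}$ be spectrally stable, $\sigma>0$ and $\max(1,\sigma)<\sigma_1<c_0$. There are $\delta_0,C>0$ with the following property. Let $f$ be a dissipative solution on $[0,T)$ with $\delta^2:=\cE[f(0)|c_0,0]\le\delta_0^2$. Then there are $T^*\in(0,T]$ and a Lipschitz function $(c,D)$ on $[0,T^*)$ such that, with
\[
\Phi(t)=\int_1^{\max(t,1)}dt'\iint_{|v|>\sigma}e^{-2a|x-D(t')|}|v|^3f(t'),
\]
either $T^*=T$ or $\Phi(T^*)=\delta_0^2$, and for all $t<T^*$
\begin{equation}\label{kin}
\cE[f(t)|c_0,D(t)]+|c(t)-c_0|^2+\int_0^tdt'\int e^{-4a|x-D|}\ee[f|c,D]\le C(\delta^2+\Phi(t)).
\end{equation}
If $T=\infty$ and $|v|\le\sigma$ on $\operatorname{supp}f(t)$ for a.e. $t>1$, then \eqref{main1}--\eqref{main3} hold.
\end{theorem}

\begin{remark}
Weak solutions cannot be avoided in Theorem \ref{thm:main}. A classical solution on $[0,1]$ can be reversed in time, so by Theorem \ref{thm:wp} its initial velocity is bounded in terms of its energy. Hence a tall and narrow bump added to $u_{c_0}$ gives smooth data, with $\delta$ as small as we like, that do not stay classical up to $t=1$. For \eqref{VP} we do not prove that $\Phi$ stays small, so there stability for all times remains conditional on $\Phi$.
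\end{remark}

Several ideas in the proof come from earlier work. Relative energy goes back to Dafermos \cite{Daf}. The derivation of orbital stability from a positive conserved energy and local decay is due to Friesecke and Pego \cite{FP}, Mizumachi \cite{Miz}, and Mizumachi, Pego and Quintero \cite{MPQ}. Monotonicity of weighted energies was introduced by Martel and Merle \cite{MM}; Maeda and Mizumachi \cite{MaMi} use it for small solutions with pressure. From \cite{BCM} we take the plan of combining virial inequalities with a linear estimate for a weaker norm.

Three further ingredients are needed. The first is a virial inequality for measures (Lemma \ref{lem:vir1}). The nonlocal energy flux is bounded, with the sharp constant, by a Cauchy--Schwarz inequality in phase space, and no pointwise information on $\rho$ is used. The second is a cutoff at distance $R$ ahead of the wave. In the weighted space of Pego and Weinstein \cite{PW} it costs a factor $e^{aR}$, but the perturbation arriving there is smaller than the one near the wave by a factor $e^{-3aR/2}$. This replaces both the auxiliary solution of \cite{Miz} and the Jost functions of \cite{BCM}. The third is the bound on the speed of the ions (Lemma \ref{lem:speed}). The usual one sided Lipschitz estimate for sticky particles is not available, because ions repel each other and clusters break up. We compare instead with the force free flow at all dyadic time scales.

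\section{Notation}

\begin{enumerate}
\item $\|\cdot\|$ is the $L^2$ norm and $\langle\cdot,\cdot\rangle$ the duality pairing. A dot is a time derivative and a prime is a space derivative.
\item We set $\|h\|_{H^s_a}=\|e^{ax}h\|_{H^s}$, $L^2_a=H^0_a$ and $\cH^s=H^{s-1}_a\times H^s_a$. For $a>0$ the derivative is an isomorphism from $H^{s+1}_a$ onto $H^s_a$.
\item The parameters are chosen in the order $1\gg R^{-1}\gg\epsilon\gg\delta_0$. The constants $C$, $\gamma>0$ and those in $\lesssim$ do not depend on them, nor on time.
\item We use the weights
\[
\chi(y)=\frac1{1+e^{3a(y-R)}},\qquad\omega_R=1-\chi,\qquad\zeta=e^{ay}\chi .
\]
Since $\omega_R'=3a\chi\omega_R$ and $e^{2ay}\chi\le e^{2aR}$, we have
\begin{equation}\label{weights}
\begin{gathered}
\tfrac12e^{-2a|y|}\le\zeta\le\min(e^{ay},e^{aR},e^{3aR-a|y|}),\qquad\zeta'=(a-3a\omega_R)\zeta,\\
\omega_R\le e^{3a(y-R)},\qquad e^{2ay}(|\chi'|^2+|\chi''|^2)+\zeta^2\omega_R\lesssim e^{2aR}\omega_R' .
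\end{gathered}
\end{equation}
\item A function $h$ of locally bounded variation takes the mean value at its jumps. Then $(h^2)'=2hh'$ as measures.
\end{enumerate}

\section{Solitary waves, linearization and modulation}

\subsection{The potential}

The next two lemmas are proved in Appendix \ref{app:B}.

\begin{lemma}\label{lem:poisson}
Let $\rho\ge0$ and $\rho-1\in H^{-1}$. The equation $-\phi''+e^\phi=\rho$ has a unique solution $\phi\in H^1$. Each of $\|\rho-1\|_{H^{-1}}$, $\|\phi\|_{H^1}$, $\mathcal W(\rho)$ is bounded in terms of any other. With $C$ depending only on them,
\[
\|\phi'\|_\infty\le C,\qquad\int\phi'^2d\rho\le C,\qquad\int h^2d\rho\le C\|h\|_{H^1}^2 .
\]
\end{lemma}

\begin{lemma}\label{lem:field}
Let $f(t)$ be states of bounded energy, with $\rho$ vaguely continuous in $t$ and $\rho_t+m_x=0$. Then $J^0:=m-\phi_{xt}$ belongs to $L^\infty_tH^1$, and
\[
\partial_te^\phi=-J^0_x,\qquad\partial_t\frac{\phi_x^2}2=\phi_x(m-J^0),\qquad
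\mathcal W(\rho(t_2))-\mathcal W(\rho(t_1))=\int_{t_1}^{t_2}\!\!\int\phi_x\,dm\,dt
\]
for all $t_1<t_2$.
\end{lemma}

\subsection{Solitary waves}

We recall the standard facts on the profiles, see \cite{Sag,HS,BK19}. They are given by
\begin{equation}\label{wave}
\rho_c(c-u_c)=c,\qquad\phi_c+\frac{u_c^2}2=cu_c,\qquad\phi_c''=e^{\phi_c}-\Big(1-\frac{2\phi_c}{c^2}\Big)^{-1/2},
\end{equation}
where $\phi_c$ is the even positive homoclinic orbit of the last equation. We have $0<u_c<c$. The origin is a saddle with exponents $\pm\mu_c$, where $\mu_c=\sqrt{1-c^{-2}}$. Hence $S_c$ is smooth in $(c,y)$, and $S_c-(1,0,0)$ and all its derivatives are $O(e^{-\mu|y|})$ for each $\mu<\mu_c$, locally uniformly in $c$. As $\varepsilon=c-1\to0$,
\begin{equation}\label{kdv}
\varepsilon^{-1}\phi_c(\cdot/\sqrt\varepsilon)\to\Psi:=3\operatorname{sech}^2(\cdot/\sqrt2)\quad\text{in }W^{1,\infty}(\R).
\end{equation}

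\subsection{Linearized operator}

Let $G_c=(-\partial_y^2+e^{\phi_c})^{-1}$. Since $\phi_c>0$, it maps $H^s_a$ to $H^{s+2}_a$ for $0<a<1$. We take as unknowns $n=\rho-\rho_c$ and $z=m-u_c\rho$. The linearization of \eqref{EP} in the frame of the wave is then
\[
\cL_c\begin{pmatrix}n\\z\end{pmatrix}=\begin{pmatrix}((c-u_c)n-z)'\\((c-u_c)z)'-u_c'z-\rho_c(G_cn)'\end{pmatrix},
\]
acting in $\cH^s$ with domain $\cH^{s+1}$. Put
\[
\xi_1=(\rho_c',\rho_cu_c'),\quad\xi_2=(\partial_c\rho_c,\rho_c\partial_cu_c),\quad\eta_1=(\rho_c',0),\quad\eta_2=(cu_c,u_c).
\]
From \eqref{wave}, the identity $G_c\rho_c'=\phi_c'$ and parity, we get
\begin{equation}\label{ker}
\cL_c\xi_1=0,\quad\cL_c\xi_2=-\xi_1,\quad\cL_c^*\eta_2=0,\quad\langle\xi_1,\eta_2\rangle=\langle\xi_2,\eta_1\rangle=0 .
\end{equation}

\begin{definition}\label{def:spec}
$S_c$ is \emph{spectrally stable} if the following holds for some $a\in(0,\mu_c/8)$. The spectrum of $\cL_c$ in $\cH^0$ meets $\{\Re\lambda\ge0\}$ only at $0$, which is an isolated eigenvalue of algebraic multiplicity two.
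\end{definition}

The next result is essentially that of \cite{HS}. Appendix \ref{app:A} gives a short proof in our spaces.

\begin{proposition}\label{prop:small}
There is $\varepsilon_0>0$ such that $S_c$ is spectrally stable for $1<c<1+\varepsilon_0$.
\end{proposition}

From now on $S_{c_0}$ is spectrally stable and $a$ is fixed. For $c$ near $c_0$ all the localized profiles above are $O(e^{-8a|y|})$. Let $\Pi$ be the spectral projection of $\cL_{c_0}$ at $0$. Its range is spanned by $\xi_1,\xi_2$. Since $\Pi^*\eta_2=\eta_2\ne0$, the vector $\eta_2$ does not annihilate this range. So \eqref{ker} gives
\begin{equation}\label{nondeg}
\text{the matrix }\langle\xi_i,\eta_j\rangle\text{ is diagonal and invertible for $c$ near $c_0$.}
\end{equation}

\subsection{Modulation}

Given a state and parameters $(c,D)$, put $y=x-D$, $w=v-\bar u$ and
\[
V=(n,z)=\Big(\rho-\bar\rho,\int wf\,dv\Big),\qquad k=\int w^2f\,dv,\qquad s=e^\phi-e^{\bar\phi}.
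\]
Thus $n=s-\psi_{xx}$. Expanding the energy and using \eqref{wave}, we find
\begin{equation}\label{expand}
E(f)-E(S_c)=\cE+\Big\langle n,\bar\phi+\frac{\bar u^2}2\Big\rangle+\langle z,\bar u\rangle=\cE+\langle V,\eta_2\rangle .
\end{equation}

Suppose that $\cE\le\epsilon^2$ and $|c-c_0|\le\epsilon$. Since $g(\psi)\gtrsim\min(\psi^2,1)$ and $\psi_{xx}\le C$, we have, as in Lemma \ref{lem:poisson},
\begin{equation}\label{basic}
\begin{gathered}
\|\psi\|_{H^1}\lesssim\epsilon,\qquad\|\psi_x\|_\infty\lesssim\epsilon^{2/3},\qquad g(\psi)=(\tfrac12+O(\epsilon))\psi^2,\\
|\langle n,h^2\rangle|\lesssim\epsilon\|h\|_{H^1}^2 .
\end{gathered}
\end{equation}
For any weight $\varpi>0$ with $|\varpi'|\le\varpi$, integration by parts and the Cauchy--Schwarz inequality give
\begin{equation}\label{dual}
|\langle\varpi n,h\rangle|+\int\varpi|h|\,|z|\lesssim\|h\|_{H^1}\Big(\int\varpi^2\ee\Big)^{1/2}.
\end{equation}
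Moreover, for any Borel set $\Omega$ and small $d=|\tilde c-c|+|\tilde D-D|$,
\begin{equation}\label{triangle}
\int_\Omega\ee[f|\tilde c,\tilde D]\lesssim\int_\Omega\ee[f|c,D]+d^2 .
\end{equation}

\begin{lemma}[Modulation]\label{lem:mod}
Let $f$ be a dissipative solution. Suppose that $\cE[f(t_0)|c_1,D_1]^{1/2}+|c_1-c_0|\le\delta_1$ with $\delta_1$ small. For $t$ near $t_0$ there is a Lipschitz, locally unique function $(c,D)$ such that
\begin{equation}\label{orth}
\langle V,\eta_1[c]\rangle=\langle V,\eta_2[c]\rangle=0
\end{equation}
and $|c(t_0)-c_1|+|D(t_0)-D_1|\lesssim\delta_1$.
\end{lemma}

\begin{proof}
The pairings in \eqref{orth} are smooth in $(c,D)$. They and their derivatives are Lipschitz in $t$, by \eqref{diss} and right continuity. At $(t_0,c_1,D_1)$ they are $O(\delta_1)$, by \eqref{dual}. There, their derivatives in $D$ and $c$ are $\langle\xi_1,\eta_j\rangle+O(\delta_1)$ and $-\langle\xi_2,\eta_j\rangle+O(\delta_1)$. By \eqref{nondeg} the implicit function theorem applies.
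\end{proof}

We write $\ee(t)$, $\cE(t)$ for \eqref{rel} at the parameters $(c(t),D(t))$. Lemma \ref{lem:mod} at $t_0=0$ and \eqref{triangle} give $\cE(0)+|c(0)-c_0|^2\lesssim\delta^2$. As long as \eqref{orth} holds, \eqref{expand} and the energy inequality give
\begin{equation}\label{energy}
\cE(t)\le\cE(0)+E(S_{c(0)})-E(S_{c(t)}).
\end{equation}

\section{Main estimates}\label{sec:main}

Let $f$ be as in Theorem \ref{thm:kin}. We argue by continuation, under the hypothesis
\begin{equation}\tag{H}\label{H}
\text{$(c,D)$ is Lipschitz, \eqref{orth} holds, $\cE\le\epsilon^2$ and $|c-c_0|\le\epsilon$ on $[0,T_1]$.}
\end{equation}
We set $\dd=|\dot D-c|+|\dot c|$ and
\[
\cN^2=\int e^{-4a|y|}\ee,\qquad\cX^2=\int\zeta^2\ee,\qquad\cY^2=\int\omega_R'\ee,\qquad\cZ=\|\chi V\|_{\cH^{-2}} .
\]
By \eqref{weights}, $\cN\le2\cX$ and $\cX\le e^{aR}\cE^{1/2}$.

\begin{proposition}\label{prop:cont}
If $R$ is large and $\epsilon$ is small, \eqref{H} implies, for $t\le T_1$,
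\[
\cE(t)+\int_0^t\cN^2\le C_R(\delta^2+\Phi(t)),\qquad|c(t)-c_0|\le C_R(\delta+\Phi(t)).
\]
\end{proposition}

This follows from the next four lemmas, all of which assume \eqref{H}. They are proved in \S\ref{sec:discr}, \S\ref{sec:vir} and \S\ref{sec:smooth}. Differential inequalities are meant in distributions. They can be integrated between any two times outside a null set, which by separability does not depend on the weight.

\begin{lemma}\label{lem:discr}
We have $|\dot c|\lesssim\cN^2$, $\dd\lesssim\cN$ and $\dd\lesssim\cZ+\epsilon\cX$.
\end{lemma}

\begin{lemma}[First virial inequality]\label{lem:vir1}
Let $0<b\le3a/2$ and $\sigma_2>\sigma$, with $\sigma_2(1-b^2)>1$. Let $x_*(t)$ be Lipschitz with $\dot x_*\ge\sigma_2$. Put
\[
\omega=\frac1{1+e^{-2b(x-x_*)}},\qquad\kappa=\sup_x\omega e^{-4a|y|}\le1 .
\]
For $\epsilon$ small, and with constants depending also on $b,\sigma_2$,
\[
\frac d{dt}\int\omega\ee+\gamma\int\omega'\ee\le C\kappa\cN^2+C\iint_{|v|>\sigma}\omega'|v|^3f .
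\]
\end{lemma}

\begin{lemma}[Second virial inequality]\label{lem:vir2}
There is a weight $\theta(y)$ with $\zeta^2\le\theta\le C\zeta^2$ such that, for $\epsilon$ small,
\[
\frac d{dt}\int\theta\ee+\gamma\cX^2\le Ce^{2aR}\cY^2+C\cZ^2+C\iint_{|v|>\sigma}\zeta^2|v|^3f .
\]
\end{lemma}

\begin{lemma}[Smoothing inequality]\label{lem:smooth}
On any interval $I=(t_1,t)\subset[0,T_1]$,
\[
\|\cZ\|_{L^2(I)}\lesssim e^{aR}\cE(t_1)^{1/2}+e^{aR}\|\cY\|_{L^2(I)}+(e^{-3aR}+\epsilon)\|\cX\|_{L^2(I)} .
\]
\end{lemma}

Entropy solutions have one more property, proved in \S\ref{sec:entropy}.

\begin{lemma}[Speed of the ions]\label{lem:speed}
If $f$ is an entropy solution and \eqref{H} holds, then $|v|\le\|u_{c_0}\|_\infty+C\epsilon^{1/3}$ on $\operatorname{supp}f(t)$ for a.e. $t\in(1,T_1)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:cont}]
By \eqref{energy} and Lemma \ref{lem:discr},
\begin{equation}\label{reduce}
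\cE(t)\lesssim\delta^2+\int_0^t\cN^2,\qquad|c(t)-c_0|\lesssim\delta+\int_0^t\cN^2 .
\end{equation}
Since $\cN^2\le\cE$, Gronwall's inequality gives $\cE\lesssim\delta^2$ for $t\le2$. For $t>2$ we choose $t_1\in(1,2)$ outside the null set and work on $I=(t_1,t)$.

We have $c_0(1-9a^2/4)>c_0\sqrt{1-\mu_{c_0}^2}=1$ and $\dot D=c_0+O(\epsilon)$. So Lemma \ref{lem:vir1} applies with $b=3a/2$, $x_*=D+R$ and a fixed $\sigma_2$ slightly below $c_0$. Then $\omega=\omega_R$, $\kappa\le e^{-3aR}$ and $\omega'\lesssim e^{3aR-2a|y|}$. Therefore
\[
\|\cY\|_{L^2(I)}^2\lesssim\delta^2+e^{-3aR}\|\cX\|_{L^2(I)}^2+e^{3aR}\Phi(t).
\]
We integrate Lemma \ref{lem:vir2} and insert Lemma \ref{lem:smooth} and the last bound. This gives
\[
\|\cX\|_{L^2(I)}^2\lesssim e^{6aR}(\delta^2+\Phi(t))+(e^{-aR}+\epsilon^2)\|\cX\|_{L^2(I)}^2 .
\]
The last term is finite, and it is absorbed for $R$ large and $\epsilon$ small. We conclude by $\cN\le2\cX$ and \eqref{reduce}.
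\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kin}]
Fix $R$ and $\epsilon$, and take $\delta_0\ll\epsilon/C_R$. Let $T^*$ be the supremum of the times $T_1<T$ for which \eqref{H} holds and $\Phi(T_1)\le\delta_0^2$. By Lemma \ref{lem:mod} and \eqref{energy}, $T^*>0$.

Suppose that $T^*<T$. By Lemma \ref{lem:discr}, $(c,D)$ extends to $T^*$, and \eqref{orth} still holds there. The right side of \eqref{energy} is continuous in $t$, and it is $O(C_R\delta_0^2)$ at $T^*$ by Lemma \ref{lem:discr} and Proposition \ref{prop:cont}. So Lemma \ref{lem:mod} extends \eqref{H} beyond $T^*$. Hence $\Phi(T^*)=\delta_0^2$. The bound \eqref{kin} follows from Proposition \ref{prop:cont} and \eqref{triangle}.

Now let $T=\infty$ and assume the condition on the support. Then $\Phi=0$ and $T^*=\infty$, so \eqref{main1} and \eqref{main2} hold. By Lemma \ref{lem:discr}, $\dot c\in L^1$ and $\dot D-c\in L^2$. This gives the first two limits in \eqref{main3}.

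For the third, fix $\sigma_2\in(\max(1,\sigma),\sigma_1)$ and a small $b$ with $\sigma_2(1-b^2)>1$. We may assume that $\epsilon$ was chosen small enough for these values. Write $\omega_0(x)=(1+e^{-2bx})^{-1}$. We apply Lemma \ref{lem:vir1} with $x_*(t')=\sigma_1t-\sigma_2(t-t')$. For a.e. $1<t_1<t$,
\[
\int\omega_0(x-\sigma_1t)\ee(t)\le\int\omega_0\big(x-\sigma_2t_1-(\sigma_1-\sigma_2)t\big)\ee(t_1)+C\int_{t_1}^\infty\cN^2 .
\]
The left side is lower semicontinuous from the right in $t$, so this holds for every $t>t_1$. The first term on the right tends to $0$ as $t\to\infty$, by dominated convergence. Then we let $t_1\to\infty$, and use \eqref{triangle} to replace $c(t)$ by $c_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:wp}, $f$ is a dissipative solution on $[0,\infty)$. We apply Theorem \ref{thm:kin} with $\|u_{c_0}\|_\infty<\sigma<\sigma_1$. Hypothesis \eqref{H} holds for all $T_1<T^*$. So, for $\epsilon$ small, Lemma \ref{lem:speed} gives $|v|\le\sigma$ on the support for a.e. $t\in(1,T^*)$. Thus $\Phi=0$ and $T^*=\infty$, and the last part of Theorem \ref{thm:kin} applies.
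\end{proof}

\section{Proof of Lemma \ref{lem:discr}}\label{sec:discr}

The modulated wave satisfies $\bar\rho_t+(\bar\rho\bar u)_x=R_1$ and $\bar u_t+\bar u\bar u_x+\bar\phi_x=R_2$, where
\[
(R_1,\rho_cR_2)=\dot c\,\xi_2-(\dot D-c)\xi_1 .
\]
We use the first two equations in \eqref{diss}, with $m=z+\bar u\rho$ and $\int v^2f\,dv=k+2\bar uz+\bar u^2\rho$. In the variables $(t,y)$ they become
\begin{equation}\label{Veq}
\begin{aligned}
n_t&=((\dot D-u_c)n-z)'-R_1,\\
z_t&=((\dot D-u_c)z)'-u_c'z-\rho_c\psi'-\rho_cR_2-N,\\
N&=k'+n\psi'+nR_2=(k-\tfrac12\psi'^2)'+s\psi'+nR_2 .
\end{aligned}
\end{equation}
Also $\psi=G_cn-G_c(e^{\phi_c}(e^\psi-1-\psi))$. We differentiate \eqref{orth} in time and use \eqref{ker}, \eqref{nondeg} and \eqref{dual}. For $\eta_2$ the linear term vanishes. The quadratic part of $\psi$ is tested against $G_c(\rho_cu_c)'=c\phi_c'$, which is localized. We obtain
\[
|\dot c|\lesssim\cN^2+\dd\cN,\qquad|\dot D-c|\lesssim|\langle(c-u_c)n-z,\rho_c''\rangle|+\dd\cN .
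\]
The pairing is $O(\cN)$ by \eqref{dual}. It is also $O(\cZ)$, because $\rho_c''/\zeta$ is bounded in $H^3$ uniformly in $R$. Since $\cN\le\epsilon$, the lemma follows. \qed

\section{Virial inequalities: proof of Lemmas \ref{lem:vir1} and \ref{lem:vir2}}\label{sec:vir}

We work in the variables $(t,x)$. Put $J=z+\bar un-\psi_{xt}$. By Lemma \ref{lem:field}, $J\in L^\infty_tH^1$ and $s_t=-J_x-R_1$. Since $s_t=e^\phi\psi_t+\bar\phi_ts$, we have
\begin{equation}\label{psit}
\psi_t=-e^{-\phi}(J_x+R_1+\bar\phi_ts).
\end{equation}
We combine the three relations in \eqref{diss} with coefficients $\bar u^2/2$, $-\bar u$ and $1$. With Lemma \ref{lem:field} and \eqref{psit}, this gives
\begin{align*}
\partial_t\frac k2+\partial_x\int\frac v2w^2f\,dv&\le-\bar u_xk-z\psi_x-zR_2,\\
\partial_t\frac{\psi_x^2}2&=\psi_x(z+\bar un-J),\\
\partial_t(e^{\bar\phi}g(\psi))&=-\psi J_x-\psi R_1-\bar\phi_te^{\bar\phi}(e^\psi-1-\psi).
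\end{align*}
We add these and use $\bar un\psi_x=\bar us\psi_x+\frac12\bar u_x\psi_x^2-\frac12(\bar u\psi_x^2)_x$. The result is
\begin{equation}\label{local}
\begin{gathered}
\partial_t\ee+\partial_xj\le C_1e^{-8a|y|}\big(\ee+\dd(|z|+|\psi|)\big),\\
j=\frac12\int vw^2f\,dv+\frac12\bar u\psi_x^2+\psi J .
\end{gathered}
\end{equation}
All terms are finite measures in $x$, with mass locally integrable in $t$. So \eqref{local} may be tested against nonnegative bounded Lipschitz weights.

Next we estimate $J$. Inserting \eqref{psit} in the definition of $J$, we get
\[
J-(e^{-\phi}J_x)_x=z+h_0+\partial_xh_1,\qquad|h_0|+|h_1|\lesssim e^{-8a|y|}(|\psi|+|\psi_x|+\dd).
\]
Let $\varpi>0$ be bounded with $|\varpi'|\le b\varpi$, $b\le2a$, and put $H=\varpi J$. We multiply by $\varpi^2J$ and use $J_x(\varpi^2J)_x=H_x^2-\varpi'^2J^2$. Since $\gamma\le e^{-\phi}\le1+C\epsilon$,
\begin{equation}\label{Jest}
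(1-b^2-C\epsilon)\|H\|^2+\gamma\|H_x\|^2\le\int\varpi Hz+\int\big(\varpi^2Jh_0-(\varpi^2J)_xh_1\big).
\end{equation}
With \eqref{dual} and $\dd\lesssim\cN$, this gives in particular
\begin{equation}\label{Jcrude}
\|e^{-2a|y|}J\|_{H^1}\lesssim\cN,\qquad\|\zeta J\|_{H^1}\lesssim\cX .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:vir1}]
Take $\varpi=\sqrt{\omega'}$. Then $|\varpi'|\le b\varpi$ and $\varpi^2\le\omega\le\kappa e^{4a|y|}$. Put $\beta=1-b^2$ and
\[
A=\iint_{|v|\le\sigma}\varpi^2(\sigma_2-v)w^2f,\qquad B=\kappa\cN^2+\iint_{|v|>\sigma}\varpi^2|v|^3f .
\]
By \eqref{local}, \eqref{basic}, \eqref{dual} and $\dot x_*\ge\sigma_2$,
\begin{equation}\label{vir1a}
\frac d{dt}\int\omega\ee\le-\frac A2-\frac{\sigma_2-C\epsilon}2\big(\|\varpi\psi\|^2+\|\varpi\psi_x\|^2\big)+\int\varpi\psi H+CB .
\end{equation}
We need a sharp bound for $\|H\|$. By \eqref{Jcrude}, the last integral in \eqref{Jest} is $O(B)$. The ions with $|v|>\sigma$ contribute to $\int\varpi Hz$ at most
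\[
\|H\|_\infty\Big(\iint_{|v|>\sigma}\varpi^2f\Big)^{1/2}\Big(\int k\Big)^{1/2}\lesssim\epsilon\|H\|_{H^1}^2+B .
\]
For the others, Young's inequality gives
\[
\iint_{|v|\le\sigma}\varpi Hwf\le\frac A{2\sigma_2\beta}+\frac\beta2\iint_{|v|\le\sigma}\frac{\sigma_2}{\sigma_2-v}H^2f .
\]
On this set $\sigma_2/(\sigma_2-v)\le1+C\bar u+C|w|$. By \eqref{basic}, Lemma \ref{lem:poisson} and \eqref{Jcrude},
\begin{gather*}
\int(1+C\bar u)H^2d\rho\le\|H\|^2+C\epsilon\|H\|_{H^1}^2+CB,\\
\iint H^2|w|f\le\|H\|_\infty\|H\|_{L^2(\rho)}\Big(\int k\Big)^{1/2}\lesssim\epsilon\|H\|_{H^1}^2 .
\end{gather*}
Inserting these bounds in \eqref{Jest}, we find $\|H\|^2\le(1+C\epsilon)A/(\sigma_2\beta^2)+CB$. Therefore
\[
\int\varpi\psi H\le\frac1{2\beta}\|\varpi\psi\|^2+\frac\beta2\|H\|^2\le\frac1{2\beta}\|\varpi\psi\|^2+\frac{1+C\epsilon}{\sigma_2\beta}\,\frac A2+CB .
\]
Since $\sigma_2\beta>1$, the first two terms are absorbed in \eqref{vir1a} with a margin. Finally $\int\varpi^2k\lesssim A+B$, because $\sigma_2>\sigma$.
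\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:vir2}]
Both $\dot D-\sigma$ and $\dot D-\bar u$ have positive lower bounds. Hence
\[
j-\dot D\ee=-\mathcal D+\psi J+O\Big(\int_{|v|>\sigma}|v|^3f\,dv\Big),\qquad\gamma_1\ee\le\mathcal D\le C\ee,
\]
for some $\gamma_1>0$. Let $\theta=\zeta^2\exp\big(\frac{C_1}{\gamma_1}\int_{-\infty}^ye^{-8a|y'|}dy'\big)$, so that
\[
\theta'=\Big(2a+\frac{C_1}{\gamma_1}e^{-8a|y|}-6a\omega_R\Big)\theta .
\]
We test \eqref{local} against $\theta$. The middle term of $\theta'$ absorbs $C_1e^{-8a|y|}\ee$. The last one is controlled by $\cY$, thanks to \eqref{weights}. With \eqref{dual} and \eqref{Jcrude} we obtain
\begin{equation}\label{vir2a}
\frac d{dt}\int\theta\ee+2a\gamma_1\cX^2\le Ce^{2aR}\cY^2+C(\|\zeta\psi\|+\dd)\cX+C\iint_{|v|>\sigma}\zeta^2|v|^3f .
\end{equation}
The Poisson equation gives $\chi\psi=G_{c_0}(\chi n+r_0)$, where
\begin{equation}\label{r0}
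r_0=-2\chi'\psi'-\chi''\psi+\chi(e^{\phi_{c_0}}\psi-s),\qquad\|r_0\|_{L^2_a}\lesssim e^{aR}\cY+\epsilon\cX .
\end{equation}
Therefore
\[
\|\zeta\psi\|^2\le\|\zeta\psi\|_{H^1}\|\zeta\psi\|_{H^{-1}}\lesssim\cX\,(\cZ+e^{aR}\cY+\epsilon\cX).
\]
We insert this and $\dd\lesssim\cZ+\epsilon\cX$ in \eqref{vir2a}, and apply Young's inequality.
\end{proof}

\section{Dispersion for the linearized equation}\label{sec:disp}

\begin{proposition}\label{prop:decay}
$\cL_{c_0}$ generates a group on $\cH^{-2}$, and for $t\ge0$
\[
\|e^{t\cL_{c_0}}(1-\Pi)\|_{\cH^{-2}\to\cH^{-2}}\le Ce^{-\gamma t}.
\]
\end{proposition}

\begin{proof}
We first straighten the flow, for any $c$. Set
\[
n=-(\rho_cr)',\qquad z=\rho_c(p-u_c'r),\qquad\alpha=\int_0^y\rho_c .
\]
Since $\alpha-y$ is bounded, this identifies $\cH^s$ with the pairs $(r,p)\in(H^s_a)^2$ of functions of $\alpha$. By \eqref{wave}, $(c-u_c)\partial_y=c\partial_\alpha$ and $\phi_c'=(c-u_c)u_c'$. So $\cL_c$ becomes
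\begin{equation}\label{A}
\mathcal A=c\partial_\alpha+\begin{pmatrix}0&1\\-\mathcal B&0\end{pmatrix},\qquad\mathcal Br=\phi_c''r+\psi',\qquad\psi=-G_c(\rho_cr)',
\end{equation}
where primes still denote $y$ derivatives. We have $(\mathcal B-e^{\phi_c})r=\psi'-\rho_cr$, and the derivative of this function is $e^{\phi_c}\psi$. Hence $\mathcal B-e^{\phi_c}$ maps $H^s_a$ to $H^{s+2}_a$. Thus $\mathcal A$ is a bounded perturbation of $c\partial_\alpha$, and it generates a group on each $(H^s_a)^2$. For large $\lambda_0$, the powers of $\lambda_0-\mathcal A$ conjugate these groups to each other. So it is enough to work in $(L^2_a)^2$.

Let $\mathcal A_1$ be \eqref{A} with $\mathcal B$ replaced by $e^{\phi_c}$. Along a characteristic of $\mathcal A_1$, the quantity $|r|^2+|p|^2$ grows at most by the factor $\exp(c^{-1}\int(e^{\phi_c}-1)d\alpha)$. Hence $\|e^{t\mathcal A_1}\|\le Ce^{-act}$. Now let $c=c_0$, $\Re\lambda\ge0$ and $(\lambda-\mathcal A)U=h$. Then
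\[
\|U\|_{L^2_a}\lesssim\|h\|_{L^2_a}+\|U\|_{H^{-1}_a},\qquad|\lambda|\,\|U\|_{H^{-1}_a}\lesssim\|h\|_{L^2_a}+\|U\|_{L^2_a}.
\]
So the resolvent is uniformly bounded for large $|\lambda|$. By spectral stability, it is bounded on the whole half plane $\Re\lambda\ge0$ when restricted to the range of $1-\Pi$. In a Hilbert space this implies exponential decay, by the Gearhart--Pr\"uss theorem \cite{Pr}.
\end{proof}

\section{Bounding $\cZ$: proof of Lemma \ref{lem:smooth}}\label{sec:smooth}

Put $W=\chi V$. We claim that
\begin{equation}\label{Weq}
\begin{gathered}
\dot W=\cL_{c_0}W+(\dot D-c)\xi_1[c_0]-\dot c\,\xi_2[c_0]+\mathcal F,\\
\|\mathcal F\|_{\cH^{-2}}\lesssim e^{aR}\cY+(e^{-3aR}+\epsilon)\cX .
\end{gathered}
\end{equation}
To see this we multiply \eqref{Veq} by $\chi$. There are five kinds of error terms.
\begin{enumerate}
\item Commuting $\chi$ with $\partial_y$ produces smooth bounded multiples of $\chi'n$ and $\chi'z$. By \eqref{dual} and \eqref{weights} they are $O(e^{aR}\cY)$ in $H^{-1}_a$.
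\item Replacing $\dot D$ and $c$ by $c_0$ in the coefficients produces errors of size $\epsilon(\|\chi n\|_{H^{-1}_a}+\|\chi z\|_{H^{-1}_a}+\|\zeta\psi'\|)\lesssim\epsilon\cX$.
\item We have $\chi\psi'=(G_{c_0}\chi n)'+(G_{c_0}r_0)'-\chi'\psi$. The last two terms are bounded by \eqref{r0} and \eqref{weights}.
\item We have $\|\chi\xi_i[c]-\xi_i[c_0]\|_{\cH^{-2}}\lesssim e^{-3aR}+\epsilon$ and $\dd\lesssim\cX$.
\item The measures $\zeta k$, $\zeta\psi'^2$ and $\zeta s\psi'$ have mass $\lesssim\int\zeta\ee\le\cE^{1/2}\cX$, and finite measures embed in $H^{-1}$. Also $\|\zeta nR_2\|_{H^{-1}}\lesssim\dd\cX$. Hence $\|\chi N\|_{H^{-2}_a}\lesssim\epsilon\cX$.
\end{enumerate}
This proves \eqref{Weq}. By \eqref{dual}, $W$ is bounded in $\cH^{-1}$, which is the domain of $\cL_{c_0}$ in $\cH^{-2}$. So Duhamel's formula holds. The projection $1-\Pi$ removes $\xi_1[c_0]$ and $\xi_2[c_0]$. Proposition \ref{prop:decay} and Young's convolution inequality then give
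\[
\|(1-\Pi)W\|_{L^2(I,\cH^{-2})}\lesssim e^{aR}\cE(t_1)^{1/2}+\|\mathcal F\|_{L^2(I,\cH^{-2})}.
\]
It remains to bound $\Pi W$. By \eqref{orth}, \eqref{dual} and \eqref{weights},
\[
|\langle W,\eta_i[c_0]\rangle|=|\langle V,\chi\eta_i[c_0]-\eta_i[c]\rangle|\lesssim(e^{-3aR}+\epsilon)\cX .
\]
Hence \eqref{nondeg} gives $\|\Pi W\|_{\cH^{-2}}\lesssim\|(1-\Pi)W\|_{\cH^{-2}}+(e^{-3aR}+\epsilon)\cX$, and the lemma follows. \qed

\section{Entropy solutions: proof of Theorem \ref{thm:wp} and Lemma \ref{lem:speed}}\label{sec:entropy}

In this section, up to the proof of Lemma \ref{lem:speed}, constants may depend on the datum. A \emph{cluster} of $X\in\cC$ is a maximal interval on which $X$ is constant. By \eqref{force}, on a cluster located at $x$ the force $F$ runs linearly from $-\phi_x(x-)$ to $-\phi_x(x+)$. So its mean there is $-\phi_x(x)$, and $\|F\|_\infty\le\|\phi_x\|_\infty$. By \eqref{cube} below, $\|F\|^2=\int e^\phi\phi_x^2\,dx$.

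\begin{lemma}\label{lem:force}
On bounded subsets of $\cC$, the density is bounded in $1+H^{-1}$ and the map $X\mapsto F[X]\in L^2$ is Lipschitz.
\end{lemma}

\begin{proof}
Let $d=\|X-X_0\|$. Let $\Omega$ be the set of $(x,\alpha)$ with $x$ between $X_0(\alpha)$ and $X(\alpha)$. Up to a null set, it is also the set where $\alpha$ lies between $M_0(x)$ and $M(x)$. On $\Omega$,
\[
|\alpha-M_0(x)|\le|F[X_0](\alpha)|+C|X(\alpha)-X_0(\alpha)|+|\phi_0'(x)| .
\]
We integrate over $\Omega\cap\{|x|<L\}$ and get
\[
\tfrac12\|M-M_0\|_{L^2(-L,L)}^2\le\|F[X_0]\|d+Cd^2+\|\phi_0'\|\,\|M-M_0\|_{L^2(-L,L)} .
\]
So $M-M_0$ is bounded in $L^2$, which is the first assertion.

Next take $X_1,X_2\in\cC$ and $q=Q_1-Q_2\in L^2$. Then $q'=\vartheta(\phi_1-\phi_2)$, with $\vartheta$ bounded above and below by positive constants. Hence $q-(q'/\vartheta)'=M_1-M_2$, and $\|q\|_{H^1}\lesssim\|M_1-M_2\|_{H^{-1}}$. The maps $X^\tau=X_1+\tau(X_2-X_1)$ lie in $\cC$ for $0\le\tau\le1$. By Lemma \ref{lem:poisson},
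\[
\langle M_1-M_2,h\rangle=\int_0^1\!\!\int(X_2-X_1)\,h(X^\tau)\,d\alpha\,d\tau\lesssim\|X_1-X_2\|\,\|h\|_{H^1}.
\]
Finally $|F[X_1]-F[X_2]|\le C|X_1-X_2|+|q(X_1)|$, and $\|q(X_1)\|\lesssim\|q\|_{H^1}$.
\end{proof}

Let $\mathsf N(X)$ be the normal cone of the closed convex set $\cC$ at $X$, and $P$ the $L^2$ projection onto $\cC$. We use the following facts on maximal monotone operators, see \cite[Ch.~III]{Br} and \cite{Mo}. For a given Lipschitz curve $Y$ in $L^2$, the inclusion $Y-\dot X\in\mathsf N(X)$ has a unique Lipschitz solution with given initial value. Two solutions satisfy $\frac d{dt}\|X_1-X_2\|\le\|Y_1-Y_2\|$. The right derivative $u=\dot X$ exists at all times, is right continuous, and is the element of least norm in $Y-\mathsf N(X)$. Finally, $X$ is the limit as $\tau\to0$ of the scheme
\begin{equation}\label{scheme}
X^{i+1}=P(X^i+\tau Y(i\tau)).
\end{equation}

\begin{lemma}\label{lem:dyadic}
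Let $(X,Y)$ be an entropy solution with $\|F\|_\infty\le F_*$. For a.e. $t$ and all $0<h\le t$,
\[
\|u(t)\|_\infty\le h^{-1}\|X(t)-X(t-h)\|_\infty+4F_*h .
\]
\end{lemma}

\begin{proof}
We recall the description of $P$ given by Natile and Savar\'e \cite{NS}, which carries over to the line. Let $Z\in\cC$, and let $\Gamma\ge0$ with $\Gamma'\in L^2$. If $Z$ is constant on each component of $\{\Gamma>0\}$, integration by parts on these components gives $\Gamma'\in\mathsf N(Z)$. Now let $Z\in X_0+L^2$. Its primitive is superlinear; let $\Gamma$ be the primitive minus its convex envelope. Then $Z^*=Z-\Gamma'$ is nondecreasing and constant on the components of $\{\Gamma>0\}$. On each of them $\int\Gamma'(X_0-Z^*)\le0$, so $\|Z^*-X_0\|\le\|Z-X_0\|$. Hence $Z^*=PZ$. In particular,
\[
PZ(\alpha)=\sup_{\alpha_1<\alpha}\inf_{\alpha_2>\alpha}\frac1{\alpha_2-\alpha_1}\int_{\alpha_1}^{\alpha_2}Z\quad\text{a.e.,}
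\]
so $P$ does not increase $L^\infty$ distances.

Put $X_1=X(t-h)$, $Y_1=Y(t-h)$ and $\tilde X(\tau)=P(X_1+\tau Y_1)=X_1+\tau Y_1-\Gamma_\tau'$. Let $\tau<\tau'$. The primitive of $X_1+\tau Y_1$ is a convex combination of that of $X_1+\tau'Y_1$ and of the convex primitive of $X_1$. Hence $\Gamma_\tau\le\frac\tau{\tau'}\Gamma_{\tau'}$. It follows that $(\Gamma_{\tau'}-\Gamma_\tau)'\in\mathsf N(\tilde X(\tau'))$, that is,
\[
\tilde X(\tau')=P\big(\tilde X(\tau)+(\tau'-\tau)Y_1\big).
\]
So $\tilde X$ solves \eqref{scheme} with $Y$ frozen at $Y_1$. We compare the two schemes step by step in $L^\infty$ and pass to the limit. This gives
\begin{equation}\label{frozen}
\|X(t-h+\tau)-\tilde X(\tau)\|_\infty\le\tfrac12F_*\tau^2 .
\end{equation}
Next,
\[
X_1+\tfrac h2Y_1=\big[\tilde X(h)+\tfrac12\Gamma_h'\big]+\tfrac12(X_1-\tilde X(h)),
\]
and the projection of the bracket is $\tilde X(h)$. Therefore
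\[
\|\tilde X(h)-\tilde X(h/2)\|_\infty\le\tfrac12\|\tilde X(h)-X_1\|_\infty .
\]
Let $\beta(h)=h^{-1}\|X(t)-X(t-h)\|_\infty$. With \eqref{frozen}, the last inequality gives $\beta(h/2)\le\beta(h)+\frac74F_*h$. We iterate, and pass to the limit at a time where $X$ is differentiable in $L^2$.
\end{proof}

To bound the displacement, let $\Delta_\ell$ be the supremum of $X(t',\alpha+\ell)-X(t',\alpha)$ over $\alpha\in\R$ and $t'\in\{t-h,t\}$. Since $X$ is nondecreasing,
\begin{equation}\label{displ}
\|X(t)-X(t-h)\|_\infty\le2\Delta_\ell+\int_{t-h}^t\sup_\alpha\frac1\ell\int_\alpha^{\alpha+\ell}|u|\,d\alpha'\,dt' .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
Lemma \ref{lem:force} and the contraction principle give a unique local solution of \eqref{incl}. It continues as long as $X$ stays bounded in $\cC$. On bounded sets, Gronwall's inequality gives Lipschitz dependence on the data.

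\emph{Mass and momentum.} Put $\nu=Y-u\in\mathsf N(X)$. For $h\in C_c^\infty$ and small $\tau$ we have $X\pm\tau h(X)\in\cC$. So $\langle\nu,h(X)\rangle=0$. By density, $u_0\circ X_0$ is orthogonal to $\mathsf N(X_0)$, and hence $u(0)=u_0\circ X_0$. If $\Theta$ is smooth, nondecreasing and Lipschitz, then $X+\tau(\Theta(Z)-\Theta(X))\in\cC$ for $Z\in\cC$ and small $\tau>0$. So
\begin{equation}\label{mono}
\langle\nu(t),\Theta(X(t'))-\Theta(X(t))\rangle\le0\quad\text{for all }t' .
\end{equation}
Let $t$ be a time where $X$ is differentiable. The left side of \eqref{mono} is maximal at $t'=t$. Hence $\langle\nu,\Theta'(X)u\rangle=0$, and by linearity $\langle\nu,h'(X)u\rangle=0$. At such a time $u$ is constant on clusters, because $X(t')$ is nondecreasing for $t'$ on both sides of $t$. So $f(t)$ is monokinetic. The mass equation is clear. The momentum equation follows from
\[
\frac d{dt}\langle u,h(X)\rangle=\frac d{dt}\langle Y,h(X)\rangle=\langle F,h(X)\rangle+\int u^2h'(X)\,d\alpha .
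\]

\emph{Energy.} Let $u_\tau$ and $F_\tau$ be the forward difference quotients of $X$ and $Y$ with step $\tau$. Let $\theta=\Theta'\ge0$ and $\theta_\tau=\int_0^1\theta(X+\tau'\tau u_\tau)\,d\tau'$. We add \eqref{mono} for the pairs $(t,t+\tau)$ and $(t+\tau,t)$, and obtain
\begin{equation}\label{quot}
\int\theta_\tau u_\tau\dot u_\tau\,d\alpha\le\int\theta_\tau u_\tau F_\tau\,d\alpha .
\end{equation}
Take $\theta=1$, integrate in time and let $\tau\to0$. For every $t$ we get
\[
\tfrac12\|u(t)\|^2\le\tfrac12\|u(0)\|^2+\int_0^t\langle u,F\rangle,\qquad\langle u,F\rangle=-\int\phi_x\,dm .
\]
With Lemma \ref{lem:field} this is $E(f(t))\le E(f(0))$. So $\|\dot X\|$ is bounded and the solution is global. By Lemma \ref{lem:poisson}, $F_*$ is bounded in terms of the energy.

For an open interval $I$ we have $\rho(I)\ge\int_Ie^\phi-2\|\phi_x\|_\infty$. Hence $\Delta_1\le C$. Lemma \ref{lem:dyadic} and \eqref{displ}, with $\ell=1$ and $h=\min(t,1)$, give $\|u(t)\|_\infty\le C(1+t^{-1})$. Thanks to this bound we can let $\tau\to0$ in \eqref{quot} for any $0\le\theta\in C_c^\infty$. For $t>0$ we obtain
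\[
\frac d{dt}\int\frac{u^2}2\theta(X)\,d\alpha\le\int\Big(\frac{u^3}2\theta'(X)+uF\theta(X)\Big)d\alpha ,
\]
which is the inequality in \eqref{diss}. The state $f(t)$ is right continuous because $u$ is.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:speed}]
Under \eqref{H} we have $F_*\lesssim1$. For an open interval $I$, \eqref{basic} gives
\[
\rho(I)\ge\int_I(\bar\rho+s)-2\|\psi_x\|_\infty\ge\tfrac12|I|-C\epsilon^{2/3}.
\]
So $\Delta_\ell\lesssim\ell+\epsilon^{2/3}$. Also $\ell^{-1}\int_\alpha^{\alpha+\ell}|u|\le\|u_c\|_\infty+(2\cE/\ell)^{1/2}$. We apply \eqref{displ} and Lemma \ref{lem:dyadic} with $\ell=\epsilon^{2/3}$ and $h=\epsilon^{1/3}$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:small}}\label{app:A}

As in \cite{HS,FP,MPQ}, we compare with KdV. Let $c=1+\varepsilon$ and $a=\sqrt\varepsilon/6$. Then $a<\mu_c/8$ for small $\varepsilon$. We study the operator \eqref{A} in $(H^1_a)^2$, and write $\partial=\partial_\alpha$. Put
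\[
\cS=-\partial e^{-\phi_c}\partial+\frac{e^{-\phi_c}}{\rho_c},\qquad\cS_0=1-\partial^2 .
\]
With $\psi$ as in \eqref{A}, the function $q=\phi_c'(\psi'-\rho_cr)-e^{\phi_c}\psi$ satisfies $-\partial q=\mathcal Br$ and $\cS q=\partial r$. Hence $\mathcal B=-\partial\cS^{-1}\partial$. Let $\mathcal A_0$ be \eqref{A} with $\cS_0$ in place of $\cS$.

In the weighted space $\partial$ has symbol $\mu=i\tau-a$, $\tau\in\R$. The symbol of $\mathcal A_0$ has eigenvalues $c\mu\pm\varsigma$, where $\varsigma=\mu(1-\mu^2)^{-1/2}$. Since $d\varsigma/d\mu=(1-\mu^2)^{-3/2}$ and $\varsigma$ is imaginary when $\mu$ is, we have $|\Re\varsigma|\le a(1+\tau^2-a^2)^{-3/2}$. So, for a small fixed $\gamma$ and $\Re\lambda\ge-\gamma\varepsilon^{3/2}$,
\begin{equation}\label{symbol}
\Re(\lambda-c\mu\pm\varsigma)\gtrsim\sqrt\varepsilon\,(\varepsilon+\min(\tau^2,1)),\qquad|\varsigma|\lesssim\min(|\mu|,1).
\end{equation}
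For these $\lambda$ the operator $\lambda-\mathcal A_0$ is invertible, and $(\lambda-\mathcal A_0)^{-1}(\lambda-\mathcal A)$ is triangular. One diagonal entry is $1$. The other is conjugate, by $\partial$, to the operator $1-\mathcal M_\lambda\mathcal V$ on $L^2_a$, where
\[
\mathcal V=\varepsilon^{-1}(\cS_0-\cS)\cS^{-1},\qquad\mathcal M_\lambda=\frac{\varepsilon\varsigma}2\Big(\frac1{\lambda-c\mu-\varsigma}-\frac1{\lambda-c\mu+\varsigma}\Big).
\]

We rescale by $\hat\alpha=\sqrt\varepsilon\alpha$ and $\lambda=\varepsilon^{3/2}\Lambda$, so that the space becomes $L^2_{1/6}$. We claim that, in norm and uniformly in $\Re\Lambda\ge-\gamma$,
\[
\mathcal M_\lambda\to\mathcal M^0_\Lambda:=-\tfrac12\hat\partial\,(\Lambda-\hat\partial+\tfrac12\hat\partial^3)^{-1}.
\]
For $|\tau|\ge L\sqrt\varepsilon$, both symbols are $O(L^{-1}+\sqrt\varepsilon)$, by \eqref{symbol}. For $|\tau|\le L\sqrt\varepsilon$ and $\hat\mu=\mu/\sqrt\varepsilon$, we have $|\lambda-c\mu-\varsigma|\gtrsim\sqrt\varepsilon$ and
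\[
\lambda-c\mu+\varsigma=\varepsilon^{3/2}\big(\Lambda-\hat\mu+\tfrac12\hat\mu^3+O_L(\varepsilon)\big).
\]
The claim follows. Next,
\[
\cS_0-\cS=\partial(e^{-\phi_c}-1)\partial+1-\frac{e^{-\phi_c}}{\rho_c},\qquad\cS^{-1}=1+\partial^2\cS_0^{-1}+O(\varepsilon).
\]
By \eqref{kdv}, $\mathcal V$ is therefore uniformly bounded, and $\mathcal V=2\Psi+o(1)+\sqrt\varepsilon\,\hat\partial\,O(1)$ in norm. The operators $\mathcal M^0_\Lambda$ and $\mathcal M^0_\Lambda\hat\partial$ are uniformly bounded. Hence, uniformly in $\Lambda$,
\begin{equation}\label{limit}
1-\mathcal M_\lambda\mathcal V\to1-2\mathcal M^0_\Lambda\Psi=(\Lambda-\hat\partial+\tfrac12\hat\partial^3)^{-1}(\Lambda-\mathcal A_{\rm KdV}),
\end{equation}
where $\mathcal A_{\rm KdV}=\hat\partial(-\frac12\hat\partial^2+1-\Psi)$.

Pego and Weinstein \cite[\S2]{PW} proved the following for $0<\hat a<\sqrt{2/3}$. In $L^2_{\hat a}$, the spectrum of $\mathcal A_{\rm KdV}$ meets $\{\Re\Lambda\ge0\}$ only at $0$, which is an isolated eigenvalue of algebraic multiplicity two. Also $\mathcal M^0_\Lambda\Psi$ is compact, and it tends to $0$ as $|\Lambda|\to\infty$ in that half plane. So, for a small $\gamma'>0$, the limit in \eqref{limit} has a uniformly bounded inverse on
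\[
\{|\Lambda|=\gamma'\}\cup\{\Re\Lambda\ge0,\ |\Lambda|\ge\gamma'\}.
\]
For small $\varepsilon$, $\mathcal A$ therefore has no spectrum in this set. By the Rouch\'e theorem for analytic Fredholm families \cite{GS}, its spectrum in $\{|\Lambda|<\gamma'\}$ consists of eigenvalues of total algebraic multiplicity two. By \eqref{ker}, the eigenvalue $0$ accounts for both. \qed

\section{Proof of Lemmas \ref{lem:poisson} and \ref{lem:field}}\label{app:B}

\begin{proof}[Proof of Lemma \ref{lem:poisson}]
Existence is proved as for $L^2$ densities in \cite{BCM}. Let $I(\phi)=\int(\frac12\phi'^2+e^\phi-1-\phi)$. Since $e^\phi-1-\phi\gtrsim\min(\phi^2,|\phi|)$, we have $\int|\phi'|\min(|\phi|,|\phi|^{1/2})\lesssim I$. Hence
\[
\|\phi\|_\infty\lesssim(1+I)^{2/3},\qquad\|\phi\|_{H^1}\lesssim(1+I)^{5/6}.
\]
So $I(\phi)-\langle\rho-1,\phi\rangle$ is strictly convex and coercive on $H^1$. Its unique critical point is bounded in terms of $\|\rho-1\|_{H^{-1}}$. Similarly, $g(\phi)\gtrsim\min(\phi^2,1)$ shows that $\mathcal W$ bounds $\|\phi\|_\infty$, and then $\|\phi\|_{H^1}$. The remaining comparisons follow from the equation.

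If $h\in L^2$ and $h'\le C$, then $\|h\|_\infty^3\lesssim C\|h\|^2$. This applies to $h=\phi'$, since $\phi''\le e^\phi$. Next, $\int h^2d\rho=\int(e^\phi h^2+2\phi'hh')\le C\|h\|_{H^1}^2$. Finally, let $[\phi'^2](x)\ge\phi'(x)^2$ be the mean of $t^2$ for $t$ between $\phi'(x-)$ and $\phi'(x+)$. Then $(\phi'^3/3)'=[\phi'^2]\phi''$ as measures, and so
\begin{equation}\label{cube}
\int[\phi'^2]\,d\rho=\int e^\phi\phi'^2\,dx .
\end{equation}
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:field}]
By Lemma \ref{lem:poisson}, $m$ is bounded in $H^{-1}$. Put $q=\phi_x(t_2)-\phi_x(t_1)-\int_{t_1}^{t_2}m\,dt$. Then
\[
q_x=e^{\phi(t_2)}-e^{\phi(t_1)}=\vartheta\,(\phi(t_2)-\phi(t_1)),
\]
with $\vartheta$ bounded above and below by positive constants. So $q\in H^1$ and $q-(q_x/\vartheta)_x=-\int_{t_1}^{t_2}m\,dt$. Hence $\|q\|_{H^1}\lesssim t_2-t_1$. This proves that $J^0\in L^\infty_tH^1$, and also the first identity.

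For the second, let $\varrho$ be an even mollifier in $x$ and let $\theta\in C_c^\infty$. Then
\[
\frac d{dt}\int\frac\theta2(\varrho*\phi_x)^2\,dx=\big\langle m-J^0,\ \varrho*(\theta\,\varrho*\phi_x)\big\rangle .
\]
As $\varrho$ concentrates, $\varrho*(\theta\,\varrho*\phi_x)$ converges boundedly and everywhere to $\theta\phi_x$, with the mean value at jumps. So we can pass to the limit between any two times. For the third identity we add $\partial_tg(\phi)=-\phi J^0_x$ and let $\theta\to1$. This is allowed because $\int|\phi_x|\,d|m|$ is bounded, by Lemma \ref{lem:poisson}.
\end{proof}

\end{document}
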